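\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fsp}{{\mathfrak{sp}}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Dc}{D_{\rm cris}}
\newcommand{\Dd}{D_{\rm dR}}

\begin{document}

\title{Calabi--Yau threefolds of given conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The third cohomology of a Calabi--Yau threefold over $\Q$ is expected to come from an automorphic form whose level is the conductor. We ask how many threefolds can share a conductor. We prove that, up to isomorphism over $\Qb$, only finitely many polarized Calabi--Yau threefolds over $\Q$ have a given degree and a given squarefree conductor. There is no hypothesis on the Hodge numbers or on integral models. The same holds for hypersurfaces in $\BP^4$. When $h^{2,1}\le 3$ we prove finiteness for every conductor.
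\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Calabi--Yau threefold over $\Q$, that is, a smooth, projective, geometrically connected threefold with trivial canonical bundle and $H^1(X,\cO_X)=0$. Put $V_\ell(X)=H^3(X_{\Qb},\Qb_\ell)$. By the {\em conductor} of $X$ we mean that of $V_7(X)$, the exponent at $7$ being read off from Fontaine's Weil--Deligne representation. The choice of $7$ is expected to be immaterial. The $L$-series of $V_\ell(X)$ is known to be automorphic when $X$ is rigid (see [GY]) and in various non-rigid cases. Among these are the threefolds on the Arakelov--Yau bound constructed by Livn\'e and Yui [LY].

We are concerned with the opposite direction: can infinitely many threefolds belong to one form, or to one level? For families over a complex curve, the Arakelov--Yau inequality [JZ] bounds the Hodge bundle in terms of the base and the number of singular fibers. Over $\Q$ no such inequality is known, and the expected finiteness is a strong form of the Shafarevich conjecture.

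Faltings [F] proved that conjecture for abelian varieties. By reduction to his theorem, it was proved for K3 surfaces by Andr\'e [A] and She [She], and for complete intersections of Hodge level at most one by Javanpeykar and Loughran [JL]. Takamatsu [T] showed that for K3 surfaces good reduction can be replaced by unramified cohomology. No such reduction is known for a general Calabi--Yau threefold. The closest result is the following.
\medskip

{\bf Theorem 1} (Lawrence and Venkatesh [LV]): {\sl For $n\ge n_0$ and $d\ge d_0(n)$, the hypersurfaces of degree $d$ in $\BP^n_\Q$ with good reduction outside a given finite set of primes are not Zariski dense in the space of all hypersurfaces.}
\medskip

This was refined in [BKU], and [ELV] gives bounds for the number of integral points of bounded height. To pass from non-density to finiteness one must treat every subvariety of the moduli space. Its monodromy group is unknown, and the Galois representations at its points are not known to be semisimple. Lawrence and Sawin [LS] overcame these difficulties for hypersurfaces in abelian varieties by using rank one local systems, which a simply connected threefold lacks. Our main observation is that for squarefree conductor both difficulties are removed by a theorem originally used to study schemes smooth over $\Z$.
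\medskip

{\bf Theorem 2} (Fontaine [Fo]): {\sl Let $W$ be a representation of $G_\Q={\rm Gal}(\Qb/\Q)$ over $\Q_7$ which is unramified outside $7$ and crystalline at $7$, with Hodge--Tate weights in $[0,3]$. Then every irreducible constituent of $W$ is a power of the cyclotomic character.}
\medskip

The degree of a polarized threefold $(X,L)$, with $L$ an ample line bundle, is $L^3$. We prove the following.
\medskip

{\bf Theorem 3}: {\sl Let $d$ and $N$ be positive integers.

(i) If $N$ is squarefree, the polarized Calabi--Yau threefolds over $\Q$ of degree $d$ and conductor $N$ fall into finitely many isomorphism classes over $\Qb$.

(ii) For every $N$, the same is true of those with $h^{2,1}\le 3$.}
\medskip

In particular, in these cases the $L$-series and the degree determine the threefold up to finitely many possibilities. We count over $\Qb$ because twisting by automorphisms that act trivially on $H^3$ does not change $V_\ell(X)$. Part (i) follows from Theorem 11, which applies to any family of threefolds with $b_1=0$. That theorem also gives the next result, whose second part is an analogue of the theorem of Birch and Merriman [BM] on binary forms.
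\medskip

{\bf Corollary 4}: {\sl Let $d\ge3$.

(i) The smooth hypersurfaces of degree $d$ in $\BP^4_\Q$ with a given squarefree conductor fall into finitely many isomorphism classes over $\Qb$.

(ii) If $\Delta$ is squarefree and prime to $14$, the integral forms of degree $d$ in five variables with discriminant $\Delta$ fall into finitely many orbits under $SL(5,\Z)$.}
\medskip

We do not settle the case of arbitrary conductor when $h^{2,1}\ge4$. Remark 13 describes the obstruction.

The plan is as follows. In Section 2 we study the Galois representations of a threefold of squarefree conductor and prove that they are semisimple. In Section 3 we adapt the method of [LV] to fibers which need not have good reduction. Section 4 proves the results on squarefree conductor. Section 5 proves Theorem 3 (ii), where semisimplicity is not available.

\section{The Galois representations}

From now on a {\em threefold} is smooth, projective and geometrically connected, with $b_1=0$. Thus $H^3$ is primitive. The cup product is a symplectic form on $V_\ell(X)$. Its multiplier $\nu$ is the $(-3)$rd power of the cyclotomic character. The {\em Hodge weights} of a de Rham representation are the jumps of the filtration on $\Dd$, so those of $V_\ell(X)$ lie in $[0,3]$. We record two standard facts.

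\smallskip
(A) {\sl If $W$ is a subquotient of $V_\ell(X)$ of dimension $w$, then $(\det W)^2\nu^{-w}$ has finite order. The Hodge weights of $W$ add up to $3w/2$, and $w$ is even.} Indeed, a Hodge--Tate character of $G_\Q$ is a power of the cyclotomic character times a character of finite order, and purity determines the power.

\smallskip
(B) {\sl A symplectic representation with no non-zero isotropic subrepresentation is semisimple. Isomorphic symplectic representations over $\Qb_\ell$ with the same multiplier are isometric.} For the first statement, an irreducible subrepresentation is non-degenerate and splits off. For the second, two invariant forms differ by a self-adjoint automorphism $s$ of the representation, and $s$ has a square root which is a polynomial in $s$.
\medskip

{\bf Proposition 5}: {\sl Let $X$ be a threefold over $\Q$ of squarefree conductor. Let $\fg$ be the Lie algebra of the Zariski closure of the image of $G_\Q$ on $V=V_7(X)$.

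(1) There is an orthogonal decomposition $V=\bigoplus V_i$ such that $\fg\supset\bigoplus\fsp(V_i)$.

(2) For every $\ell$, the representation $V_\ell(X)$ is semisimple.}
\medskip

{\bf Proof}: Let $R$ be the set of non-zero $\delta\in V$ for which the operator $N_\delta=\langle\,\cdot\,,\delta\rangle\delta$ lies in $\fg$. Its span $V'$ is Galois stable and defined over $\Q_7$.

Consider the Weil--Deligne representation of $V$ at a prime $q$. Inertia acts through a finite subgroup of the symplectic group, so its invariants have even codimension. The conductor exponent is at most $1$. Hence inertia acts trivially, and the monodromy operator $N_q$ has rank at most $1$.

For $q\ne7$ it is clear that $N_q\in\fg$. For $q=7$, the operator $N_7$ is a tensor derivation of the fiber functor $D_{\rm st}$ on the category generated by $V|_{G_{\Q_7}}$. Over $\Qb_7$ this functor is isomorphic to the forgetful one, so $N_7$ also gives an element of $\fg$, which induces the monodromy operator on each subquotient.

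Thus every $N_q$ is zero or equal to some $N_\delta$ with $\delta\in R$, and it vanishes on $V/V'$. So $V/V'$ is unramified outside $7$ and crystalline at $7$. It is pure of odd weight, so Theorem 2 gives $V/V'=0$.

Join $\delta,\delta'\in R$ when $\langle\delta,\delta'\rangle\ne0$. Let $R_i$ be the connected components of this graph and $V_i$ their spans. The $V_i$ are mutually orthogonal and span $V$, so they are non-degenerate and their sum is direct. A non-zero subspace of $V_i$ stable under the $N_\delta$ contains some $\delta\in R_i$, and hence all of $R_i$. An irreducible subalgebra of $\fsp(V_i)$ generated by operators $N_\delta$ is all of $\fsp(V_i)$, by [D2, Lemme 5.11]. This proves (1).

Choose $e$ divisible by the order of every root of unity of degree at most $(\dim V)!$ over $\Q$. By (1), the Zariski closure of the Galois image contains a maximal torus of $Sp(V)$. By Chebotarev's theorem there is a prime $q\nmid 7\ell$ of good reduction such that $\Frob_q$ has distinct eigenvalues and
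\[\prod_{\alpha\in I}(\alpha^2/q^3)^e\ne1\]
for every non-empty set $I$ of eigenvalues containing no pair $\{\alpha,q^3/\alpha\}$. The eigenvalues are independent of $\ell$. Those on a non-zero isotropic subrepresentation of $V_\ell(X)$ would form such a set $I$, contradicting (A). Now (2) follows from (B). \qed
\medskip

Next let $X$ be any threefold over $\Q$. Let $\rho_\ell$ be the semisimplification of $V_\ell(X)$, and $G_\ell$ the Zariski closure of its image. At a prime $p$ of good reduction we identify $\Dc(\rho_p)$ with the space of $\rho_p$ by an isomorphism of fiber functors. The crystalline Frobenius $\varphi$ then lies in $G_p$, and the filtration is split by a cocharacter of $G_p^0$. By [KM], $\varphi$ has the same eigenvalues as $\Frob_p$ on $\rho_7$ when $p\neq7$. The following lemma is a form of Serre's theory of Frobenius tori [Se].
\medskip

{\bf Lemma 6}: {\sl There are infinitely many primes $p$ of good reduction with the following properties.

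(1) No quotient of two distinct eigenvalues of $\varphi$ is a root of unity. The number of distinct eigenvalues is the number of distinct weights of a maximal torus of $G_7^0$.

(2) The generalized eigenspaces of $\varphi$ are the weight spaces of a maximal torus $T$ of $G_p^0$.

(3) There is a function $\mu$ on the eigenvalues of $\varphi$ with this property. If $W$ is a subquotient of $\rho_p$ for an open subgroup of $G_\Q$ containing $G_{\Q_p}$, its Hodge weights are the $\mu(\alpha)$, where $\alpha$ runs over the eigenvalues of $\varphi$ on $\Dc(W)$. If $G_p^0$ is a torus, then $F^i\Dc(\rho_p)$ is the sum of the generalized eigenspaces with $\mu(\alpha)\ge i$.}
\medskip

We call such primes {\em generic}.
\medskip

{\bf Proof}: Let $s_\ell$ be the number of distinct weights of a maximal torus of $G_\ell^0$, and let $e$ be as above. For a good prime $q\ne\ell$, all positive powers of $\Frob_q^e$ have the same number of distinct eigenvalues, so this number is at most $s_\ell$. By Chebotarev's theorem, equality holds for infinitely many $q$ with $\Frob_q\in G_\ell^0$. Hence $s_\ell$ is independent of $\ell$.

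Take such a prime $p$ for $\ell=7$. Then (1) holds. The semisimple part of a power of $\varphi$ lies in a maximal torus $T$ of $G_p^0$ and has $s_p$ distinct eigenvalues, which gives (2). For (3), conjugate the splitting cocharacter into $T$ by an element of $G_p^0$. This does not change its weights on any $W$. \qed
\medskip

Since $\rho_p\simeq\rho_p^\vee\otimes\nu$, we have $\mu(\alpha)+\mu(p^3/\alpha)=3$.

\section{Families with many fibers of bounded ramification}

Let $f:\cX\to B$ be a smooth projective family of threefolds over a smooth connected quasi-projective variety over $\Q$. Throughout this section we assume:
\smallskip

$(*)$ {\sl There are a finite set $S$ of primes and a Zariski dense set $\Sigma\subset B(\Q)$ such that $V_7(X_b)$ is unramified outside $S$ for all $b\in\Sigma$.}
\smallskip

\noindent To {\em thin} $\Sigma$ is to replace it by a Zariski dense subset. An invariant with finitely many values becomes constant after thinning.

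By the Hermite--Minkowski theorem we may thin $\Sigma$ so that the reduction modulo $7$ of $H^3(X_{b,\Qb},\Z_7)/{\rm torsion}$ is a fixed representation $\bar\rho$. The isomorphisms between $\bar\rho$ and the corresponding sheaf form a finite \'etale cover of $B$, to which the points of $\Sigma$ lift over $\Q$. We replace $B$ by a component of this cover in which the lifts are dense.

The monodromy group is now trivial modulo $7$, hence neat. Its Zariski closure $H$ is therefore connected, and it is semisimple by [D1]. Choose a smooth compactification $\bar B$ whose boundary has simple normal crossings. The local monodromies are unipotent. Let $B^+\supset B$ be the complement in $\bar B$ of the boundary components with non-trivial monodromy. The $\ell$-adic local systems extend to $B^+$, and so does the variation of Hodge structure $V_\C=R^3f_*\C$ (see [Sm]).
\medskip

{\bf Lemma 7}: {\sl The points of $\Sigma$ are integral on $B^+$ outside a fixed finite set of primes. After thinning, the semisimplification $\rho_\ell$ of $V_\ell(X_b)$ is independent of $b\in\Sigma$, for every $\ell$.}
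\medskip

{\bf Proof}: Spread out $f$, $\bar B$ and the boundary, and let $q\notin S$ be large. Suppose that $b$ meets boundary components modulo $q$ with multiplicities $n_j>0$. Let $N_j$ be the commuting logarithms of their monodromies. By Abhyankar's lemma [SGA1, XIII.5], inertia at $q$ acts on $V_7(X_b)$ through the powers of $\exp(\sum n_jN_j)$. So $\sum n_jN_j=0$. The monodromy weight filtration is constant on the open cone spanned by the $N_j$, by [CK]. Hence all the $N_j$ vanish, which is the first assertion.

For these $q$ the sheaf is lisse on the model of $B^+$. So the trace of $\Frob_q$ on $V_7(X_b)$ depends only on the image of $b$ in the finite set $B^+({\mathbb F}_q)$. By Faltings' argument [F, proof of Satz 5], finitely many such traces determine $\rho_7$. Finally, $\rho_7$ determines every $\rho_\ell$. \qed
\medskip

The Lie algebra $\fh$ of $H_\C$ carries a Hodge structure of weight $0$, and each simple factor is graded. The {\em level} of a factor is the largest $k$ for which it has a non-zero part of type $(-k,k)$. Let $r$ be the generic rank of the period map of $V_\C$. If $H=1$ then $r=0$, by the theorem of the fixed part.
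\medskip

{\bf Lemma 8}: {\sl Suppose that $r>0$. Then $r\ge2$. If all simple factors of $\fh$ are of type $A$ or $C$, one of them has level at least $2$.}
\medskip

{\bf Proof}: If $r=1$, the period map factors through a non-constant morphism from $B^+_\C$ to a smooth algebraic curve [BBT]. This curve carries a non-constant variation of Hodge structure, so it is hyperbolic.

If all factors are of type $A$ or $C$ and have level at most $1$, the period map goes to a connected Shimura variety of abelian type [D3, 2.3.10]. Then a finite \'etale cover of $B^+_\C$ has a non-constant morphism to a fine moduli space of polarized abelian varieties.

In either case, spread the morphism out over a finitely generated ring. The target has finitely many points in such a ring, by the theorems of Siegel, Lang and Faltings (see [L], [FW, Ch.~VI] and [U]). With Lemma 7 and the Chevalley--Weil theorem, this contradicts the density of $\Sigma$. \qed
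\medskip

In each cohomology theory, let $E\subset\End H^3(X_b)$ be the commutant of the geometric monodromy. By [D1, 4.1.1], $E$ is the image of $H^6$ of a smooth compactification of $\cX\times_B\cX$. Its realizations therefore correspond under the comparison isomorphisms.
\medskip

{\bf Lemma 9}: {\sl Let $p$ be a sufficiently large prime. After thinning, $\Sigma$ lies in a closed $p$-adic polydisc $\Omega$ in an affine open subset of $B^+$, and there exist

\begin{itemize}
\item a symplectic space $D$ over $\Qb_p$ with a similitude $\varphi$ of multiplier $p^3$,
\item a subalgebra $E\subset\End D$ normalized by $\varphi$,
\item an analytic map $\Phi$ from $\Omega$ to the variety of flags in $D$,
\end{itemize}

\noindent with the following properties for each $b\in\Sigma$.

(1) The representation $V_p(X_b)$ is crystalline at $p$, and
\[\Dc(V_p(X_b))\simeq(D,\varphi,\Phi(b)),\]
compatibly with the symplectic forms and with $E$.

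(2) Under the resulting identification $D=H^3_{\rm dR}(X_b)\otimes\Qb_p$, the Taylor series of $\Phi$ at $b$ is the formal period map of the Gauss--Manin connection.}
\medskip

{\bf Proof}: Fix $b_0\in\Sigma$, and take $p$ so large that $X_{b_0}$ has good reduction and Lemma 7 applies. For each $b$, the representation $V_p(X_b)$ is potentially semistable, and its constituents are those of $V_p(X_{b_0})$. So inertia acts on its Weil--Deligne representation unipotently and through a finite group, hence trivially. The monodromy operator vanishes because all Frobenius eigenvalues have the same absolute value. Thus $V_p(X_b)$ is crystalline.

The $p$-adic local system on $B^+$ is de Rham by [LZ]. Over $B$, its filtered connection $\Dd$ is the Gauss--Manin connection [Sc]. We now use a theorem of Shimizu [Shi], as Betts and Stix do in [BS, \S3]. It says that, for a de Rham local system on a smooth variety over $\Q_p$, every $\Q_p$-point has a polydisc neighborhood on which $\Dd$ has a horizontal basis, and that parallel transport between $\Q_p$-points of this polydisc comes from an isomorphism of the $(\varphi,N,G_{\Q_p})$-modules of the stalks.

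By Lemma 7, $\Sigma$ lies in a compact subset of $B^+(\Q_p)$. So one such polydisc $\Omega$ contains a dense subset of $\Sigma$. Let $D$ be the space of horizontal sections on $\Omega$, and let $\Phi$ be given by the Hodge filtration. The cup product and the elements of $E$ are horizontal on the connected space $\Omega\cap B$, so they descend to $D$. \qed
\medskip

Fix an isomorphism $\Qb_p\simeq\C$. By [D4], $V_\C$ is a sum of complex variations of Hodge structure which are irreducible under $H$. Let $U$ be a summand of multiplicity one on which $H$ acts through $Sp(U)$ or $SL(U)$. It is cut out by a primitive central idempotent of $E$, which also defines a subspace $D_U\subset D$. Let $\cF$ be the flag variety of $Sp(D_U)$ or $SL(D_U)$ containing the flags $\Phi_U(b)=\Phi(b)\cap D_U$. Let $r(U)$ be the generic rank of the period map of $U$.

The next statement is a variant of [LV, Lemma 9.3].
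\medskip

{\bf Proposition 10}: {\sl Suppose that $r(U)<\dim\cF$. Then the flags $\Phi_U(b)$, $b\in\Sigma$, do not all lie in a Zariski closed subset $Z\subset\cF$ of codimension at least $r(U)$.}
\medskip

{\bf Proof}: Suppose they do. After thinning we may take $Z$ irreducible.

First let $\Psi$ be a local complex period map of $U$, and let $A$ be an irreducible component of $\Psi^{-1}(Z)$. Near a general point, $A$ contains the fiber of $\Psi$ through that point. Hence
\[\codim A\le r(U)-\dim\Psi(A).\]
If $\Psi(A)$ is not a point, then $\codim A<\codim Z$. If it is a point, the same inequality holds with $Z$ replaced by that point. The Ax--Schanuel theorem of Bakker and Tsimerman [BT, Theorem 1.1] says that such a component of excess dimension lies in a proper algebraic subvariety of $B_\C$. So every germ of $\Psi^{-1}(Z)$ is annihilated by a non-zero regular function.

Now let $k$ be a finite extension of $\Q_p$ over which $D_U$ and $Z$ are defined. The affinoid $\Phi_U^{-1}(Z)$ has finitely many irreducible components. One of them, say $A'$, contains a dense subset of $\Sigma$. Choose $b$ in this subset, and let $I$ be the ideal of $\Phi_U^{-1}(Z)$ in the completed local ring of $B_k$ at $b$.

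By Lemma 9 (2), $\Phi_U$ and $\Psi$ have the same Taylor series at $b$. So, by the previous paragraph and the Nullstellensatz, some non-zero regular function over $\C$ on the affine set of Lemma 9 lies in the ideal generated by $I$. Expand its coefficients in a basis of $\C$ over $k$. Working modulo each power of the maximal ideal, we obtain a non-zero regular function $g\in I$ defined over $k$. An affinoid domain injects into its completed local rings, so $g$ vanishes on $A'$. This contradicts density. \qed

\section{Squarefree conductor}

We can now prove our main result.
\medskip

{\bf Theorem 11}: {\sl Let $\cX\to M$ be a smooth projective family of threefolds over a scheme of finite type over $\Q$, and let $N$ be squarefree. The points $b\in M(\Q)$ for which $X_b$ has conductor $N$ lie in finitely many smooth, geometrically connected, locally closed subvarieties, on each of which the period map of $H^3$ is constant.}
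\medskip

{\bf Proof}: Let $B$ be a smooth affine dense open subset of a component of the Zariski closure of these points. Then $(*)$ holds. By noetherian induction it suffices to show that $r=0$. Suppose that $r>0$, and use the notation of Section 3.

We first determine $\fh$. Fix $b\in\Sigma$ and view $\fh$ inside $\fsp(V_7(X_b))$. The Galois image normalizes the geometric monodromy. So $\fh$ is normalized by the algebra $\fs=\bigoplus\fsp(V_i)$ of Proposition 5. Then $\fh+\fs$ is a semisimple Lie algebra in which $\fh$ is an ideal.

This algebra contains a Cartan subalgebra of the full symplectic algebra, together with all the long roots $\pm2\epsilon_i$. If it contains one of the four roots $\pm\epsilon_i\pm\epsilon_j$, it contains them all. Hence $\fh+\fs=\bigoplus\fsp(U_j)$ for an orthogonal decomposition $\bigoplus U_j$, and $\fh$ is the sum of some of the $\fsp(U_j)$.

By Lemma 8, one factor $\fsp(U)$ of $\fh$ has level at least $2$. The summand $U$ of $V_\C$ then has Hodge numbers $(s,t,t,s)$ with $s\ge1$. The tangent space of $\cF$ has graded pieces in degrees $-1$, $-2$, $-3$, of dimensions
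\[st+\tfrac12t(t+1),\qquad st,\qquad \tfrac12s(s+1).\]
By Griffiths transversality, $r(U)$ is at most the first of these numbers. Therefore
\begin{equation}\label{room}
\dim\cF-r(U)\ \ge\ st+\tfrac12s(s+1)\ \ge\ s+t .
\end{equation}

Apply Lemma 9 at a large generic prime $p$. By Proposition 5 (1) and Lemma 6 (1), every positive power of $\varphi$ has distinct eigenvalues. Since $\varphi$ permutes the primitive central idempotents of $E$, some power of it preserves $D_U$. So $D_U$ is a sum of eigenlines of $\varphi$. The centralizer of $\varphi$ in $Sp(D)$ thus preserves $D_U$, and it acts there through a torus of dimension $s+t$.

By Proposition 5 (2), Lemma 7 and (B), the representations $V_p(X_b)$, $b\in\Sigma$, are all isometric. So the flags $\Phi_U(b)$ lie in one orbit of this torus. By (\ref{room}), the orbit has codimension at least $r(U)$, and $r(U)<\dim\cF$. This contradicts Proposition 10. \qed
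\medskip

{\bf Proof of Theorem 3 (i) and Corollary 4}: By [KoM], the polarized Calabi--Yau threefolds of degree $d$ over $\Q$ are fibers at rational points of one family of finite type. The same is clear for hypersurfaces. Infinitesimal Torelli holds in both cases. For Calabi--Yau threefolds it is the isomorphism
\begin{equation}\label{tor}
H^1(X,T_X)\simeq{\rm Hom}(H^{3,0},H^{2,1}),
\end{equation}
and for hypersurfaces it is due to Griffiths [G]. So the Kodaira--Spencer map vanishes on each subvariety given by Theorem 11, and the geometric fibers over it are isomorphic. This proves Theorem 3 (i) and Corollary 4 (i).

Let $F$ be a form of discriminant $\Delta$. Modulo a prime dividing $\Delta$, the hypersurface $F=0$ has a single singular point, which is an ordinary double point [PS]. By the Picard--Lefschetz formula [SGA7, XV], its conductor divides $\Delta$. Isomorphic smooth hypersurfaces in $\BP^4$ are projectively equivalent, and the discriminant determines the scaling of $F$ up to finitely many choices. So these forms lie in finitely many orbits of $SL(5,\C)$. The orbits are closed, since smooth forms are stable. The integral points of a closed orbit fall into finitely many orbits of $SL(5,\Z)$, by [BH, Theorem 6.9]. \qed
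\medskip

{\bf Remark 12}: {\sl A hypersurface has squarefree conductor if it is smooth modulo $2$ and $7$, and modulo every other prime is smooth or has a single node. This condition fails in codimension $2$. By Ekedahl's sieve [E], it holds for a positive proportion of the integral forms of each degree, and in particular of the quintics.}

\section{Threefolds with at most three moduli}

We now prove Theorem 3 (ii). As in Section 4, it suffices to derive a contradiction from $(*)$ and $r>0$, for a family of Calabi--Yau threefolds with $h^{2,1}\le3$. The representations $V_p(X_b)$ may now fail to be semisimple. Following [LV], we use (A) to turn a subrepresentation into a Schubert condition on $\Phi(b)$.
\medskip

{\bf The monodromy group}: The algebra $\fh$ has a faithful symplectic representation of dimension at most $8$, so its simple factors are of type $A$ or $C$. By Lemma 8, $r\ge2$ and some factor has level at least $2$. This factor is not ${\mathfrak{sl}}_2$, since its Hodge filtration would then be flat by Griffiths transversality. It acts non-trivially on $H^{3,0}$, and hence on the irreducible summand $U$ containing $H^{3,0}$. Put $a=h^{2,1}(U)$. By (\ref{tor}),
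\[2\le r=r(U)\le a .\]

If $U$ contains $H^{0,3}$, it is symplectic of dimension $6$ or $8$. In these dimensions the only irreducible symplectic Lie algebra with a simple factor of rank at least $2$ is $\fsp(U)$.

Otherwise $U\cap\bar U=0$, so $\dim U\le4$, and $U$ has Hodge numbers $(1,2,1,0)$. Then $H$ acts through $SL(U)$ or $Sp(U)$. In the second case the line $H^{3,0}$ would move in a Legendrian curve of $\BP^3$, contradicting $r\ge2$. This leaves the cases of Table 1.
\[
\begin{array}{|c|c|c|c|c|}\hline
\# & \mbox{Group} & \mbox{Hodge numbers of $U$} & \dim\cF & a\\ \hline
1 & Sp(6) & (1,2,2,1) & 8 & 2\\ \hline
2 & Sp(8) & (1,3,3,1) & 13 & 3\\ \hline
3 & SL(4) & (1,2,1,0) & 5 & 2\\ \hline
\end{array}
\]
\centerline{Table 1: The possible monodromy groups}
\medskip

By Proposition 10 it is enough to find, in each case, a large prime at which the flags $F=\Phi_U(b)$ lie in a finite union of subvarieties of codimension at least $a$.
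\medskip

{\bf Cases \#1 and \#2}: Take $p$ generic. The summand $U$ is the only one of dimension at least $6$, so it defines a subrepresentation $U_b$ of $V_p(X_b)$. Only finitely many semisimplifications occur among the subquotients of the $U_b$.

By Lemma 6 (3), the eigenvalues of $\varphi$ on $D_U$ come in pairs $\{\alpha,p^3/\alpha\}$. One pair is simple, with Hodge weights $3,0$. The other pairs have Hodge weights $2,1$, and their multiplicities add up to $a$. Let $m$ be the largest multiplicity. At most one pair is repeated.

If $U_b$ has no non-zero isotropic subrepresentation, then by (B) $F$ lies in one of finitely many orbits of the centralizer of $\varphi$ in $Sp(D_U)$. This group has dimension at most $1+a^2$, so the orbits have codimension at least $3$.

Otherwise let $W\subset D_U$ come from an isotropic subrepresentation. It is stable under the semisimple part $\varphi_s$ of $\varphi$. If it meets the two eigenspaces of a pair of multiplicity $m$ in dimensions $i$ and $j$, it lies in one of finitely many families of dimension
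\begin{equation}\label{mod}
i(m-i)+j(m-i-j).
\end{equation}
For $m\le2$ this is at most $1$. By (A), $\dim W$ is $2$ or $4$, and the mean of its Hodge weights is $3/2$. The weights $3$ and $0$ do not both occur, since $F^3\subset W$ implies $W\subset(F^3)^\perp=F^1$. If $W$ is Lagrangian, exactly one of them occurs.

Suppose that $\dim W=4$. Then $a=3$ and $W$ is Lagrangian, so $i+j=m$ and (\ref{mod}) is at most $2$. The weights are $(2,2,2,0)$ or $(3,1,1,1)$. In the first case $\dim(F^2\cap W)=3$, a condition of codimension $6$. In the second case $F^3\subset W$, a condition of codimension $4$. Here $W$ has no weight $2$, so $ij=0$ and (\ref{mod}) vanishes. Both cases leave codimension at least $4$.

Suppose that $\dim W=2$. The weights are $(2,1)$. Thus $F^3\subset W^\perp$, which has codimension $2$. Also the Lagrangian $F^2/F^3$ of $F^1/F^3$ meets the image of $W$, which has codimension $a-1$. For fixed $W$ we get codimension $a+1$, and this suffices when $m\le2$.

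There remains $\dim W=2$ with $m=a=3$. Then $W$ moves in a family of dimension $3$, which is homogeneous under the centralizer of $\varphi_s$. The quotient $W^\perp/W$ has Hodge numbers $(1,1,1,1)$. The corresponding representation has no non-zero isotropic subrepresentation, since this would be a Lagrangian with weights $(2,1)$. By (B), the flag induced on $W^\perp/W$ lies in one of finitely many orbits of a two-dimensional torus, in a flag variety of dimension $4$. The map to this flag variety is equivariant for the stabilizer of $W$, so we gain two more conditions. The codimension is at least $4+2-3=3$, as required.
\medskip

{\bf Case \#3}: Here $V_\C=U\oplus U'$, where $U$ and $U'$ are dual, non-isomorphic Lagrangians. We have corresponding decompositions $V_\ell(X_b)=U_b\oplus U_b'$ and $D=D_U\oplus D_{U'}$. A point of $\cF$ is a line $F^3$ in a hyperplane $F^2$ of $D_U$.

The group $G_\Q$ permutes $U_b$ and $U_b'$ through a quadratic character $\eta$, which may depend on $b$ and $\ell$. It is odd, because complex conjugation on $X_b(\C)$ exchanges $H^{3,0}$ and $H^{0,3}$. It occurs in $\End\rho_\ell$. So it is unramified outside the product $N_0$ of the bad primes of one fixed fiber; at $\ell$ we use that a crystalline character of finite order is unramified. Hence
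\begin{equation}\label{inert}
\eta(q)=-1\quad\mbox{for every prime } q\equiv-1 \pmod{8N_0}.
\end{equation}

Call a subspace {\em homogeneous} if it is the sum of its intersections with the two summands. At any large prime there are two possibilities for each $b$.
\smallskip

(a) There is no non-zero homogeneous isotropic subrepresentation. The proof of (B) shows that $V_p(X_b)$ is semisimple and that, together with its decomposition, it lies in one of finitely many isometry classes. So $F$ lies in one of finitely many orbits of the centralizer $C$ of $\varphi$ in $GL(D_U)\subset Sp(D)$.
\smallskip

(b) There is such a subrepresentation. It gives $W\subset D$, and we put
\[W_1=W\cap D_U\ \subset\ W_2=W^\perp\cap D_U .\]
Since $W\cap D_{U'}$ is dual to $D_U/W_2$, (A) says that the Hodge weights of $W_1$ and of $D_U/W_2$ have the same sum. If $\dim W_1=1$, both weights are $2$, so $W_1\subset F^2$ and $F^3\subset W_2$. If $\dim W_1=2$, its weights are $(3,1)$ or $(2,2)$, so $F^3\subset W_1$ or $W_1\subset F^2$. For fixed $W$, each case has codimension $2$.
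\smallskip

Now take $p$ generic. Then $\varphi$ preserves $D_U$, for otherwise $-\alpha$ would be an eigenvalue along with $\alpha$. If the eigenvalues on $D_U$ are distinct, the orbits of $C$ have dimension at most $3$ and there are finitely many $W$, so we are done. Otherwise, by Lemma 6 (3), there is one double eigenvalue, of Hodge weight $2$, and there are two simple ones.

Suppose that $G_p^0$ is a torus. In case (a), Lemma 6 (3) determines $F$. In case (b) with $\dim W_1=2$, the Hodge weights determine $W_1$. In case (b) with $\dim W_1=1$, the line $W_1$ lies in the double generalized eigenspace, and $W_2$ is the sum of $W_1$ and the two simple eigenlines. So $W$ depends on at most one parameter. The quotient $W_2/W_1$ has weights $(3,1)$, so by (A) the subquotient corresponding to $W^\perp/W$ has no non-zero homogeneous isotropic subrepresentation. It is therefore semisimple, and Lemma 6 (3) determines the image of $F^3$ in $W_2/W_1$. This is one more condition, and the codimension is at least $2+1-1=2$.

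Suppose finally that $G_p^0$ is not a torus. We change to a prime at which $\varphi$ exchanges the two summands. The double weight of $T$ on the semisimplification $U_b^{\rm ss}$ is fixed by the Weyl group, so it extends to a character $\chi$ of $G_p^0$. The derived group acts faithfully on $U_b^{\rm ss}$ with weights $(x,0,0,-x)$, so it has rank one.

Let $c\in G_p$ be the image of complex conjugation. It carries $U_b^{\rm ss}$ to $(U_b^{\rm ss})^\vee\otimes\nu$. Hence, for $g\in G_p^0$,
\[\chi((cg)^2)=\nu(g)=-\nu(cg),\qquad \det\bigl((cg)^2\,|\,U_b^{\rm ss}\bigr)=\nu(g)^4 .\]
So $-(cg)^2/\nu(cg)$ has eigenvalues $1,1,\lambda,\lambda^{-1}$ on each summand. The image of $(cg)^2$ in the adjoint group $PGL(2)$ ranges over a dense set, so $\lambda\ne\pm1$ for general $g$. By Chebotarev's theorem there are arbitrarily large primes $q\equiv-1\pmod{8N_0}$ for which $-\Frob_q^2/q^3$ has these eigenvalues, with $\lambda\neq\pm1$.

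Apply Lemma 9 at such a prime $q$. By (\ref{inert}), $\varphi$ now exchanges $D_U$ and $D_{U'}$. On $D_U$ put
\[\beta(x,y)=\langle x,\varphi y\rangle,\qquad u=-\varphi^2/q^3 .\]
The form $\beta$ is non-degenerate and $u$-invariant, and $\beta(y,x)=\beta(ux,y)$. The group $C$ is the automorphism group of $\beta$. The eigenvalues of $u$ are $1,1,\lambda,\lambda^{-1}$.

Let $P$ be the generalized eigenspace of $u$ for $1$. The form $\beta$ is non-degenerate on $P$, and it is not alternating there, since that would force $u=-1$ on $P$. So $\beta(x,x)$ is a non-zero quadratic form on the plane $P$. The automorphism group of $(P,\beta)$ therefore has dimension $1$, and $\dim C=2$. This settles case (a).

In case (b) we have $W=W_1\oplus\varphi W_1$, where $W_1$ is $u$-stable and isotropic for $\beta$. So $W_1$ is a sum of lines chosen from the eigenlines for $\lambda^{\pm1}$ and the at most two isotropic lines of $P$. There are finitely many $W$, and the codimension is $2$. This completes the proof of Theorem 3 (ii). \qed
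\medskip

{\bf Remark 13}: {\sl For $h^{2,1}=4$ the count above is no longer sufficient. Suppose that the $L$-series is $L(g,s)L(A,s-1)^4$, with $g$ a newform of weight $4$ and $A$ an elliptic curve. An isotropic subrepresentation $H^1(A)(-1)^{\oplus2}$ then gives only codimension $3$, and we cannot rule out non-semisimple representations of this kind. High powers of an elliptic $L$-series do occur: up to quadratic twists, the threefolds of [LY] have the factor $L(A,s-1)^6$. For squarefree conductor, Proposition 5 excludes repeated factors.}

\end{document}
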